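\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\V}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bM}{\mathbf M}
\newcommand{\bfCoh}{\mathbf{Coh}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Cohb}{\mathsf{Coh}^{\mathsf b}}
\newcommand{\Cohwb}{\mathsf{Coh}^{\mathsf{wb}}}
\newcommand{\Cyc}{\mathsf{Cyc}}
\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\Perf}{\mathsf{Perf}}
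\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Spec}{\mathsf{Spec}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\RG}{\mathsf R\Gamma}
\newcommand{\B}{\mathsf B}
\newcommand{\dR}{\mathsf{dR}}
\newcommand{\Dol}{\mathsf{Dol}}
\newcommand{\ext}{\mathsf{ext}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\ostar}{\circledast}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Categorified Hall algebras in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

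\begin{abstract}
Porta and Sala constructed categorified Hall algebras for coherent sheaves on a surface, and for Higgs sheaves, flat bundles and local systems on a curve. We construct categorified Hall algebras of all four kinds for a smooth projective variety of any dimension. We prove that the Hall product preserves bounded coherent complexes if and only if all $\Ext$ groups of odd degree at least three vanish, so the category must in general be changed. For local systems, flat bundles and semistable (Higgs) sheaves, the product always preserves a completion of the bounded category. We identify the K-theory spectrum of this completion with a completion of G-theory, and obtain K-theoretical Hall algebras in every dimension. For zero-dimensional sheaves the resulting algebra is, rationally, an explicit shuffle algebra. On the stack of all coherent or Higgs sheaves, the product preserves a category of K-homology cycles.
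\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to construct \textit{categorified Hall algebras} of smooth projective varieties of any dimension. The notion is due to Porta and Sala \cite{PS}. Their main theorem \cite[Theorem~4.9]{PS} provides an $\mathbb E_1$-monoidal structure on the bounded coherent complexes over a derived moduli stack $\bM$. The stack may classify coherent sheaves on a curve or a surface, or else Higgs sheaves, flat bundles or local systems on a curve. All these abelian categories have homological dimension at most two, and a two-dimensionality hypothesis remains in the generalization by Diaconescu, Porta and Sala \cite{DPS}.

We determine the exact range in which the theorem of Porta and Sala holds as stated. We then give categories for which it holds in every dimension.

\subsection{The Hall convolution product beyond dimension two}

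Let $X$ be a smooth connected projective complex variety of dimension $n$. Let $Y$ be either $X$ or one of its shapes $X_\B$, $X_\dR$, $X_\Dol$. Coherent sheaves on these shapes are local systems, flat bundles and Higgs sheaves on $X$, respectively. Let $\bM$ be the derived stack $\bfCoh(Y)$ of coherent sheaves on $Y$, or an open substack closed under extensions. The stack $\bM^\ext$ of exact sequences $0\to E'\to E\to E''\to 0$ carries two maps
\[
	\bM\times\bM \xleftarrow{\ p\ } \bM^\ext \xrightarrow{\ q\ } \bM\ ,
\]
which record $(E',E'')$ and $E$. The Hall product of two quasi-coherent complexes is
\begin{equation}\label{eq:product}
	\cF\ostar\cG\coloneqq q_\ast p^\ast(\cF\boxtimes\cG)\ .
\end{equation}

In homological dimension two the map $p$ is derived lci, so $\ostar$ preserves $\Cohb(\bM)$. In higher dimension, $\Ext^3(E'',E')$ contributes polynomial generators of homological degree two to the functions on the fibers of $p$. A product of bounded complexes can then have infinitely many nonzero homotopy sheaves, and the sum
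\begin{equation}\label{eq:sum}
	\sum_i(-1)^i\,[\pi_i(\cF\ostar\cG)]
\end{equation}
has no meaning in $G_0(\bM)$. Allowing all almost perfect complexes does not help, since the functor $\cF\mapsto\bigoplus_{k\geq0}\cF[2k]$ forces their K-theory to vanish.

Our starting point is that a monomial of degree $k$ in these generators has weight $k$ for the scalar automorphisms of $E''$. A given perfect complex therefore detects only finitely many of them.

\subsection{Main results}

\subsubsection*{Categorified Hall algebras}

By a \textit{moduli stack of finite length} we mean one of the following:
\begin{itemize}
	\item the stack $\bfCoh(X_\B)$ or $\bfCoh(X_\dR)$;
	\item the stack of Gieseker semistable sheaves, or of semistable Higgs sheaves, with a fixed reduced Hilbert polynomial of any degree;
	\item the stack of zero-dimensional sheaves on a smooth quasi-projective variety.
\end{itemize}
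Such a stack is graded by the multiplicity, $\bM=\coprod_{r\geq0}\bM_r$, and the truncation of $\bM_r$ has a good moduli space $h\colon {}^{\mathsf{cl}}\bM_r\to M_r$. We call an almost perfect complex $\cF$ on $\bM_r$ \textit{weakly bounded} if, for every vector bundle $V$ on $\bM_r$,
\[
	h_\ast(V^\vee\otimes\pi_i\cF)=0\qquad\text{for } i\gg0\ .
\]
Let $\Cohwb(\bM_r)_w$ be the category of such complexes of weight $w$ for the scalar automorphisms, and set $\Cohwb(\bM)\coloneqq\bigoplus_{r,w}\Cohwb(\bM_r)_w$. This category contains each $\Cohb(\bM_r)$, and its objects are bounded on the stable locus.

\begin{theorem}[see Theorem~\ref{thm:wb}]\label{thm:A}
	Let $\bM$ be a moduli stack of finite length on a variety of any dimension. Then $\ostar$ defines an $\mathbb E_1$-monoidal structure on the stable $\infty$-category $\Cohwb(\bM)$.
\end{theorem}

The full stacks $\bfCoh(X)$ and $\bfCoh(X_\Dol)$ have no good moduli space in general. On them we use the category $\Cyc$ of \textit{cycles}. Its objects are pushed forward from a quasi-compact open substack and pair finitely with every family of perfect complexes (Definition~\ref{def:cycles}).

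\begin{theorem}[see Theorem~\ref{thm:cycles}]\label{thm:B}
	For $X$ of any dimension and $Y\in\{X,X_\B,X_\dR,X_\Dol\}$, the product $\ostar$ defines an $\mathbb E_1$-monoidal structure on $\Cyc(\bfCoh(Y))$. Every point of $\bfCoh(Y)$ gives a nonzero class in its Grothendieck group.
\end{theorem}

The change of category cannot be avoided.

\begin{theorem}[see Theorem~\ref{thm:range} and Corollary~\ref{cor:range}]\label{thm:C}
	Let $\bM$ be $\bfCoh(Y)$ or a moduli stack of finite length. The product $\ostar$ preserves bounded coherent complexes if and only if $\Ext^i(E'',E')=0$ for all objects $E',E''$ of $\bM$ and all odd $i\geq3$. For $\bM=\bfCoh(Y)$ this happens exactly in the following cases:
	\begin{enumerate}
		\item $Y=X$ and $n\leq2$;
		\item $Y=X_\Dol$ and $n\leq1$;
		\item $Y=X_\B$ or $X_\dR$, and either $n\leq1$ or $H^{\mathrm{odd}}(X,L)=0$ for every local system $L$.
	\end{enumerate}
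\end{theorem}

The last case already goes beyond homological dimension two. It includes all surfaces with finite fundamental group.

\subsubsection*{Decategorification}

Let $\cC_V$ be the Serre subcategory of coherent sheaves $\cF$ such that $h_\ast(V^\vee\otimes\cF)=0$. Letting $V$ grow along the sequence of \S\ref{ss:K}, we define the \textit{completed G-theory}
\[
	\widehat G(\bM_r)_w\coloneqq\lim_V K\big(\Coh^\heartsuit(\bM_r)_w/\cC_V\big)\ .
\]
Like G-theory, it depends only on the truncation of $\bM_r$.

\begin{theorem}[see Theorem~\ref{thm:K} and Corollary~\ref{cor:ring}]\label{thm:D}
	Let $\bM$ be a moduli stack of finite length. There are equivalences of spectra
	\[
		K(\Cohwb(\bM_r)_w)\simeq\widehat G(\bM_r)_w\ .
	\]
	Hence $\bigoplus_{r,w}\widehat G(\bM_r)_w$ is an $\mathbb E_1$-ring spectrum. The sum \eqref{eq:sum} converges in the completed Grothendieck group and defines an associative product on it.
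\end{theorem}

These groups surject onto $G_0$ of the stable loci and of the moduli spaces $M_r$. For zero-dimensional sheaves we compute the algebra.

\begin{theorem}[see Theorem~\ref{thm:shuffle}]\label{thm:E}
	Let $X$ be a smooth quasi-projective variety of any dimension. With rational coefficients, the completed K-theoretical Hall algebra of zero-dimensional sheaves on $X$ is isomorphic to the completed shuffle algebra with kernel
	\[
		\zeta(t)=\sum_{k\geq0}\,[\Sym^k(\cO_\Delta[-1])]\,t^k\in K_0(X\times X)[[t]]\ .
	\]
\end{theorem}

Theorem~\ref{thm:B} is less complete than Theorem~\ref{thm:A}. The category $\Cyc(\bfCoh(X))$ need not contain all of $\Cohb(\bfCoh(X))$, and we do not compute its K-theory. Some loss is unavoidable. By Proposition~\ref{prop:local}, already for $X=\mathbb P^3$, any Zariski-local enlargement of $\Cohb(\bfCoh(X))$ that is closed under $\ostar$ kills a generator of $G_0$ of an open substack.

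\subsection{Historical background}

K-theoretical Hall algebras of surfaces were defined by Zhao \cite{Zhao} and by Kapranov and Vasserot \cite{KV}, and categorified in \cite{PS}. Shuffle algebras of surfaces are due to Negu\c{t} \cite{Neg}, and a comparison homomorphism is constructed in \cite{Zhao}.

In higher dimension there are Hall algebras of a different kind, which use a Calabi--Yau structure. They include the cohomological Hall algebras of Kinjo, Park and Safronov \cite{KPS}, the categorical ones of P\u{a}durariu \cite{Pad} and Toda \cite{Toda} for quivers with potential and local surfaces, and Cao's algebra of $\C^4$ \cite{Cao}. We use no such structure.

The closest work is that of Halpern-Leistner and of Karpov and Moreira. The weight argument of \S\ref{ss:weights} is a variant of the baric decomposition of a $\Theta$-stratum \cite{HL1}. Our cycles are a version in families of the K-homology cycles of \cite{HL2}, where completions by weights are used for non-abelian localization. Karpov and Moreira \cite{KM} define an associative product on the K-homology groups of moduli stacks. It is built from the whole normal complex of the direct sum map, whereas \eqref{eq:product} involves half of that complex, and it is defined on groups rather than on categories.

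The endomorphism algebras of \S\ref{ss:K} are those studied by \v{S}penko and Van den Bergh \cite{SvdB}. Theorem~\ref{thm:D} uses the compatibility of K-theory with infinite products, due to Carlsson and, in the form we need, to Kasprowski and Winges \cite{KW}.

\subsection{Outline}

In \S\ref{s:ext} we recall the moduli stacks and filter the structure sheaf of the stack of extensions by weight. The monoidal categories are constructed in \S\ref{s:hall}. Theorem~\ref{thm:C} is proved in \S\ref{s:bounded}, and \S\ref{s:decat} treats K-theory.

\subsection{Notations and conventions}

We work over $\C$ with homological indexing. Derived stacks are $1$-Artin, locally almost of finite type, and have affine diagonal. A complex is almost perfect if it is locally bounded below with coherent homotopy sheaves, and $\Cohb$ denotes the locally bounded almost perfect complexes. The letter $K$ stands for connective K-theory.

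We use two standard facts freely. Pushforward along a quasi-compact morphism of such stacks satisfies base change and the projection formula \cite[Corollary~1.4.5]{DG}. Pushforward along a proper representable morphism preserves almost perfect complexes \cite[Theorem~5.6.0.2]{SAG}, and hence also $\Cohb$.

\section{Derived moduli stacks of extensions}\label{s:ext}

\subsection{The convolution diagram}

From now on $\bM$ is either $\bfCoh(Y)$ or a moduli stack of finite length. We write $\bM=\coprod_\alpha\bM_\alpha$ for its decomposition by the Hilbert polynomial, or by the multiplicity in the finite length case. The following results of Porta and Sala do not use any bound on the dimension.

\begin{proposition}[{\cite[Proposition~3.6, \S4.2 and the proof of Theorem~4.9]{PS}}]\label{prop:PS}
	\hfill
	\begin{enumerate}
		\item The map $p\colon\bM^\ext_{\alpha,\beta}\to\bM_\alpha\times\bM_\beta$ is the linear stack $\V(\cE)$ of the perfect complex $\cE$ dual to $\mathsf R\Hom(E'',E')[1]$. In particular, $\pi_i(\cE_{(E',E'')})\simeq\Ext^{i+1}(E'',E')^\vee$.
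		\item The map $q\colon\bM^\ext_{\alpha,\beta}\to\bM_{\alpha+\beta}$ is representable by proper schemes.
		\item The product \eqref{eq:product} underlies an $\mathbb E_1$-monoidal structure on $\bigoplus_\alpha\QCoh(\bM_\alpha)$. Its unit is the structure sheaf of $\bM_0=\Spec(\C)$.
	\end{enumerate}
\end{proposition}

Here a point of $\V(\cE)$ over $f\colon\Spec(R)\to\bM\times\bM$ is a map $f^\ast\cE\to R$. If $s$ is the zero section, then $\Sigma\coloneqq q\circ s$ is the direct sum map. A full subcategory that contains the unit and is closed under $\ostar$ inherits the $\mathbb E_1$-monoidal structure, so only closure under $\ostar$ will have to be checked.

For moduli stacks of finite length we also use Simpson's construction of moduli spaces.

\begin{proposition}[{\cite[Theorems~1.21 and~4.7, Proposition~6.1]{Sim}}]\label{prop:Simpson}
	Let $\bM$ be of finite length. There is a vector bundle $\cV$ on $\bM_r$, of some rank $N$, such that the truncation of its frame bundle is a scheme of finite type with a quasi-projective good quotient $M_r$ by $\GL_N$. Two objects have the same image in $M_r$ if and only if they have the same Jordan--H\"older factors. The closed points of $\bM_r$ are the semisimple objects.
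\end{proposition}

The fiber of $\cV$ at $E$ is $H^0(E(m))$ with $m\gg0$, or the stalk at a base point in the Betti case. For zero-dimensional sheaves we take $m=0$. The frame bundle is then affine over the symmetric power of $X$, and the quasi-projective case follows by restriction from a smooth compactification.

An open substack of $\bM_r$ is \textit{saturated} if it is the preimage of an open subset of $M_r$. It is \textit{affine saturated} if this subset is affine; it then has the form $[\Spec(R)/\GL_N]$ for a derived ring $R$. We use the same terms for $\bM_r\times\bM_{r'}$. The direct sum descends to a map $M_r\times M_{r'}\to M_{r+r'}$, and an extension has the same Jordan--H\"older factors as the split one. Thus, for $U\subset\bM_{r+r'}$ saturated,
\begin{equation}\label{eq:saturated}
	\Sigma^{-1}U\text{ is saturated}\qquad\text{and}\qquad q^{-1}U=p^{-1}\Sigma^{-1}U\ .
\end{equation}

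\subsection{Weights on linear stacks}\label{ss:weights}

An action of $\B\G_m$ on a derived stack $Z$ gives an orthogonal decomposition $\QCoh(Z)\simeq\prod_{w\in\Z}\QCoh(Z)_w$ by weights, see \cite[\S2.1]{HL2}. Weights add under tensor products, and $\RG(Z,-)$ depends only on the component of weight zero.

Scalar automorphisms define such an action on $\bM$, and weights add under $\ostar$. On $\bM\times\bM$ we let $\B\G_m$ act \textit{through the second factor}. Then $\cE$ has weight one.

In this subsection $Z$ is any quasi-compact derived stack with a $\B\G_m$-action, and $\cE\in\Perf(Z)$ has weight one and tor-amplitude $\geq-1$. We write $p\colon\V\coloneqq\V(\cE)\to Z$ for the projection and $s$ for the zero section.

\begin{lemma}\label{lem:tower}
	The map $s$ is affine. There is a tower $\cdots\to\cJ_2\to\cJ_1\to\cJ_0=\cO_\V$ in $\QCoh(\V)$ such that:
	\begin{enumerate}
		\item the cofiber of $\cJ_{k+1}\to\cJ_k$ is $s_\ast\Sym^k\cE$;
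		\item for every $\cP\in\Perf(\V)$ there is $c\in\Z$ such that $p_\ast(\cJ_k\otimes\cP)$ has weights $\geq k+c$ for all $k$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Choose a smooth atlas $\Spec(R)\to Z$ and extend it by the action to $\Spec(R)\times\B\G_m\to Z$. Pullback along this map is a conservative functor $\cH\mapsto\cH_R$ to graded $R$-modules, and it turns weights into degrees.

	Choose a map $R^m[-1]\to\cE_R$ that is surjective on $\pi_{-1}$, and let $\cE'$ be its cofiber. Then $\cE'$ is connective and perfect. Put $S\coloneqq\Sym_R(\cE')$, with $\cE'$ in degree one. The map $\Spec(S)\to\V(\cE_R)$ is a $\G_m$-equivariant torsor under $\G_a^m$, whose ring of functions $O$ is generated in degree one. For $\cG\in\QCoh(\V)$, let $\cG_S$ be the graded $S$-module obtained by pullback. Descent and base change give equivalences of graded modules
	\begin{equation}\label{eq:chart}
		(p_\ast\cG)_R\simeq\mathsf{Tot}(\cG_S\otimes O^{\otimes\bullet})\ ,\qquad
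		(s^\ast\cG)_R\simeq\cG_S\otimes_SR\ ,\qquad
		(s_\ast\cH)_S\simeq\cH_R\otimes O\ .
	\end{equation}
	For the last one, note that the base change of $s$ to $\Spec(S)$ has source $\Spec(R)\times\G_a^m$. This also shows that $s$ is affine.

	We first check that the canonical map $\Sym\,\cE\to p_\ast\cO_\V$ is an equivalence. Let $C^\bullet$ be the \v{C}ech conerve of $\cE_R\to\cE'$. By \eqref{eq:chart}, the degree $k$ part of $(p_\ast\cO_\V)_R$ is $\mathsf{Tot}(\Sym^kC^\bullet)$. The normalization of $C^\bullet$ vanishes in cosimplicial degrees $>1$, and its totalization is $\cE_R$. Hence $\mathsf{Tot}((C^\bullet)^{\otimes k})\simeq\cE_R^{\otimes k}$. The claim follows because $\Sym^k$ is a natural retract of the $k$-th tensor power.

	Say that $\cG$ has \textit{order} $\geq k$ if $\cG_S$ lies in degrees $\geq k$. In that case \eqref{eq:chart} shows that $p_\ast\cG$ has weights $\geq k$. It also shows that the natural map $(p_\ast\cG)_k\to(s^\ast\cG)_k$ is an equivalence, since over $R$ both sides are the degree $k$ part of $\cG_S$.

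	The complex $\cJ_0$ has order $\geq0$. Given $\cJ_k$ of order $\geq k$, define
	\[
		\cJ_{k+1}\coloneqq\mathsf{fib}\big(\cJ_k\longrightarrow s_\ast((s^\ast\cJ_k)_k)\big)\ .
	\]
	Both terms have order $\geq k$, and $p_\ast$ turns this map into the projection of $p_\ast\cJ_k$ onto its part of weight $k$. So $\cJ_{k+1}$ has order $\geq k+1$, and by induction $p_\ast\cJ_k\simeq\bigoplus_{j\geq k}\Sym^j\cE$. This proves (1).

	If $\cP$ is perfect, then $\cP_S$ lies in the thick subcategory generated by finitely many twists of $S$. Thus $\cP$ has order $\geq c$ for some $c$, and $\cJ_k\otimes\cP$ has order $\geq k+c$. This proves (2).
\end{proof}

\begin{corollary}\label{cor:filtration}
	Let $\cP\in\Perf(\V)$ and $b\in\Z$. There is $k_0\geq0$ with the following properties, for every $\cH\in\QCoh(Z)_b$ and every open $Z'\subset Z$:
	\begin{enumerate}
		\item $\RG(p^{-1}Z',\,p^\ast\cH\otimes\cJ_k\otimes\cP)\simeq0$ for $k\geq k_0$;
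		\item $\RG(p^{-1}Z',\,p^\ast\cH\otimes\cP)$ has a finite filtration with graded pieces
		\[
			\RG(Z',\,\cH\otimes\Sym^k\cE\otimes s^\ast\cP)\ ,\qquad 0\leq k<k_0\ .
		\]
	\end{enumerate}
\end{corollary}

\begin{proof}
	The complex in (1) is $\RG(Z',\cH\otimes p_\ast(\cJ_k\otimes\cP))$. It vanishes as soon as $b+k+c>0$. Statement (2) follows from (1), Lemma~\ref{lem:tower}(1) and the projection formula for $s$.
\end{proof}

\section{Higher-dimensional categorified Hall algebras}\label{s:hall}

\subsection{Weakly bounded complexes}

Let $\bM$ be of finite length. A finite-dimensional representation $V$ of $\GL_N$ defines, through $\cV$, a vector bundle on $\bM_r$, which we also denote by $V$. For a quasi-coherent sheaf $\cF$ set
\[
	\Phi_V(\cF)\coloneqq h_\ast(V^\vee\otimes\cF)\ .
\]
This functor is exact and preserves coherence \cite[Theorem~4.16]{Alp}. If $U$ is affine saturated, then $\RG(U,-)$ is $t$-exact. For every complex $\cF$ we therefore have
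\begin{equation}\label{eq:exact}
	\pi_i\RG(U,V^\vee\otimes\cF)\simeq\Gamma(h(U),\Phi_V(\pi_i\cF))\ .
\end{equation}
On $\bM_r\times\bM_{r'}$ the K\"unneth formula gives
\begin{equation}\label{eq:Kunneth}
	\Phi_{V\boxtimes V'}(\pi_k(\cF\boxtimes\cG))\simeq\bigoplus_{i+j=k}\Phi_V(\pi_i\cF)\boxtimes\Phi_{V'}(\pi_j\cG)\ .
\end{equation}
Every representation of the product of the two groups is a summand of some $V\boxtimes V'$.

\begin{definition}
	A complex $\cF\in\QCoh(\bM_r)$ is \textit{$V$-negligible} if $\Phi_V(\pi_i\cF)=0$ for all $i$. It is \textit{weakly bounded} if it is almost perfect and, for every representation $V$, we have $\Phi_V(\pi_i\cF)=0$ for $i\gg0$. The same terms apply on $\bM_r\times\bM_{r'}$.
\end{definition}

Both conditions define thick stable subcategories.

\begin{lemma}\label{lem:test}
	Let $U$ be a saturated open substack of $\bM_r$ or of $\bM_r\times\bM_{r'}$, and let $\cP\in\Perf(U)$.
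	\begin{enumerate}
		\item If $\cF$ is weakly bounded, then $\RG(U,\cF\otimes\cP)$ is bounded.
		\item There is $V$ such that $\RG(U',\cF\otimes\cP)\simeq0$ for every $V$-negligible $\cF$ and every saturated open $U'\subset U$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Cover $U$ by finitely many affine saturated opens $U_a$. The representations form a set of compact generators of $\QCoh(U_a)$. So there is one $V$ such that each $\cP|_{U_a}$ lies in the thick subcategory generated by $V^\vee$. By \eqref{eq:exact}, both statements hold for sections over an affine saturated open contained in some $U_a$. Such opens are closed under intersection, and every saturated open of $U$ is a finite union of them. We conclude by Mayer--Vietoris.
\end{proof}

Taking for $\cP$ a vector bundle, we see that weak boundedness does not depend on $\cV$ and agrees with the definition in the introduction.

\begin{theorem}\label{thm:wb}
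	Let $\bM$ be a moduli stack of finite length. The Hall product restricts to functors
	\[
		\Cohwb(\bM_r)_a\times\Cohwb(\bM_{r'})_b\longrightarrow\Cohwb(\bM_{r+r'})_{a+b}\ ,
	\]
	and it makes $\Cohwb(\bM)$ an $\mathbb E_1$-monoidal stable $\infty$-category.
\end{theorem}

\begin{proof}
	Let $\cF$ and $\cG$ be weakly bounded, of weights $a$ and $b$. Since $q$ is proper, $\cF\ostar\cG$ is almost perfect. Let $V$ be a representation and let $U\subset\bM_{r+r'}$ be affine saturated. By \eqref{eq:saturated},
	\[
		\RG(U,V^\vee\otimes(\cF\ostar\cG))\simeq\RG(p^{-1}\Sigma^{-1}U,\,p^\ast(\cF\boxtimes\cG)\otimes q^\ast V^\vee)\ .
	\]
	By Corollary~\ref{cor:filtration}, this complex has a finite filtration with graded pieces
	\begin{equation}\label{eq:pieces}
		\RG\big(\Sigma^{-1}U,\,(\cF\boxtimes\cG)\otimes\Sym^k\cE\otimes\Sigma^\ast V^\vee\big)\ ,\qquad0\leq k<k_0\ .
	\end{equation}
	The complex $\cF\boxtimes\cG$ is weakly bounded by \eqref{eq:Kunneth}. The complex $\Sym^k\cE$ is perfect, being a retract of $\cE^{\otimes k}$. Hence each piece is bounded by Lemma~\ref{lem:test}(1). Finitely many such $U$ cover $\bM_{r+r'}$, so \eqref{eq:exact} shows that $\cF\ostar\cG$ is weakly bounded. The unit is bounded, and Proposition~\ref{prop:PS}(3) supplies the monoidal structure.
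\end{proof}

The same argument shows that the product is continuous.

\begin{lemma}\label{lem:continuity}
	Fix $r$, $r'$, $b$ and a representation $V$ for $\bM_{r+r'}$. There are representations $V'$ and $V''$ with the following property. Let $\cF\in\QCoh(\bM_r)$ and $\cG\in\QCoh(\bM_{r'})_b$. If $\cF$ is $V'$-negligible or $\cG$ is $V''$-negligible, then $\cF\ostar\cG$ is $V$-negligible.
\end{lemma}

\begin{proof}
	The integer $k_0$ in \eqref{eq:pieces} depends only on $V$ and $b$. Apply Lemma~\ref{lem:test}(2) to $\bigoplus_{k<k_0}\Sym^k\cE\otimes\Sigma^\ast V^\vee$ on $\bM_r\times\bM_{r'}$, and use \eqref{eq:Kunneth}.
\end{proof}

\subsection{The stack of all sheaves}

Now let $\bM=\bfCoh(Y)$.

\begin{definition}\label{def:cycles}
	Let $j\colon U\to\bM_\alpha$ be a quasi-compact open substack. A complex $\cF\in\QCoh(U)$ is a \textit{cycle} if $\RG(U\times T,\cF\otimes\cP)$ is a perfect $\cO(T)$-module, for every affine derived scheme $T$ almost of finite type and every $\cP\in\Perf(U\times T)$.

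	We let $\Cyc(\bM_\alpha)_w\subset\QCoh(\bM_\alpha)$ be the full subcategory of the complexes $j_\ast\cF$, where $U$ varies and $\cF$ is a cycle of weight $w$. We set $\Cyc(\bM)\coloneqq\bigoplus_{\alpha,w}\Cyc(\bM_\alpha)_w$.
\end{definition}

For $T=\Spec(\C)$ this is the condition of \cite[\S1.1]{HL2}. By the projection formula, the pushforward of a cycle to a larger quasi-compact open is a cycle. Hence $\Cyc(\bM)$ is a thick stable subcategory. For a cycle $\cF$ on $U$ and $\cP\in\Perf(\bM)$, the Euler characteristic $\chi(\cF,\cP)$ of $\RG(U,\cF\otimes\cP)$ defines a pairing between $K_0(\Cyc(\bM))$ and $K_0(\Perf(\bM))$.

\begin{theorem}\label{thm:cycles}
	The Hall product makes $\Cyc(\bfCoh(Y))$ an $\mathbb E_1$-monoidal stable $\infty$-category, and
	\[
		\chi(\cF\ostar\cG,\cP)=\sum_{k\geq0}\chi(\cF\boxtimes\cG,\ \Sym^k\cE\otimes\Sigma^\ast\cP)\ ,
	\]
	where the sum is finite. Every $\C$-point $E$ determines a cycle $\delta_E$ with $\chi(\delta_E,\cO)=1$.
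\end{theorem}

\begin{proof}
	Let $\cF$ and $\cG$ be cycles of weights $a$ and $b$ on $U_1$ and $U_2$. The stack $W\coloneqq p^{-1}(U_1\times U_2)$ is quasi-compact, so $q$ restricts to a map $q'\colon W\to U$ for some quasi-compact open $U$. By base change, $j_\ast\cF\ostar j_\ast\cG$ is the pushforward from $U$ of $\cH\coloneqq q'_\ast p^\ast(\cF\boxtimes\cG)$.

	Let $\cP\in\Perf(U\times T)$, and apply Corollary~\ref{cor:filtration} with $Z=U_1\times U_2\times T$. It gives a finite $\cO(T)$-linear filtration of $\RG(U\times T,\cH\otimes\cP)$ with graded pieces
	\[
		\RG(U_1\times U_2\times T,\,(\cF\boxtimes\cG)\otimes\cP_k)\ ,\qquad\cP_k\coloneqq\Sym^k\cE\otimes\Sigma^\ast\cP\ .
	\]
	Each $\cP_k$ is perfect. Since $\cF$ is a cycle, the pushforward of $\cF\otimes\cP_k$ to $U_2\times T$ is perfect, as one checks on an affine atlas. Since $\cG$ is a cycle, each graded piece is then a perfect $\cO(T)$-module. Thus $\cH$ is a cycle, and the case $T=\Spec(\C)$ gives the formula.

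	Finally, let $\delta_E$ be the weight zero part of the pushforward of $\C$ along $E\colon\Spec(\C)\to\bM$. Its pairing with $\cP$ is the weight zero part of $\cP|_{\{E\}\times T}$. This is perfect, and it is $\cO(T)$ when $\cP=\cO$.
\end{proof}

The algebras of semistable sheaves, for all polarizations, embed in this one.

\begin{proposition}
	Let $j\colon\bM'\to\bfCoh(X)$ be a stack of semistable sheaves with fixed reduced Hilbert polynomial. Then $j_\ast$ embeds $\Cohwb(\bM')$ fully faithfully in $\Cyc(\bfCoh(X))$, and it commutes with $\ostar$.
\end{proposition}

\begin{proof}
	The functor $j_\ast$ is fully faithful. It commutes with $\ostar$ by base change, because $\bM'$ is closed under extensions.

	Let $\cF$ be weakly bounded on $\bM'_r$ and let $\cP$ be perfect. The complex $\RG(\bM'_r,\cF\otimes\cP)$ is bounded by Lemma~\ref{lem:test}. Its homotopy groups are finite-dimensional because the moduli space is projective.

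	To allow a parameter $T$, it suffices to know that perfect complexes generate $\QCoh(\bM'_r)$, since their pullbacks then generate $\Perf(\bM'_r\times T)$ as a thick subcategory. The spectra of the invariant rings of the affine saturated opens glue to a quasi-compact separated derived scheme $M$, and $\bM'_r$ is affine over $M\times\B\GL_N$. The category $\QCoh(M)$ has a perfect generator \cite{Toen}. The pullbacks of its twists by representations generate $\QCoh(\bM'_r)$.
\end{proof}

\section{Boundedness of the Hall product}\label{s:bounded}

\subsection{The exact range}

\begin{theorem}\label{thm:range}
	Let $\bM$ be $\bfCoh(Y)$ or a moduli stack of finite length. The following are equivalent:
	\begin{enumerate}
		\item $\cF\ostar\cG\in\Cohb(\bM_{\alpha+\beta})$ for all $\alpha,\beta$, all $\cF\in\Cohb(\bM_\alpha)$ and all $\cG\in\Cohb(\bM_\beta)$;
		\item $\Ext^i(E'',E')=0$ for all $E',E''\in\bM(\C)$ and all odd $i\geq3$.
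	\end{enumerate}
\end{theorem}

\begin{proof}
	Assume (2). Since $q$ is proper, it is enough to show that $p$ locally has finite tor-amplitude. In the notation of the proof of Lemma~\ref{lem:tower}, we must bound the tor-amplitude of $S=\Sym_R(\cE')$ over $R$.

	At a closed point $y=(E',E'')$ we have $\pi_i(\cE'_y)\simeq\Ext^{i+1}(E'',E')^\vee$ for $i\geq1$, and this vanishes for even $i$. So $\Sym(\cE'_y)$ is the tensor product of a polynomial ring in homological degree zero and a finite-dimensional exterior algebra. It lies in homological degrees $[0,c]$, where $c$ can be chosen independently of $y$ because $\cE'$ is perfect. Each perfect complex $\Sym^k\cE'$ therefore has tor-amplitude in $[0,c]$, and so does their sum $S$.

	Now assume that (2) fails, and suppose first that $\bM$ is of finite length. By d\'evissage, (2) fails for two simple objects $E'$ and $E''$. Their residual gerbes are closed substacks isomorphic to $\B\G_m$. Let $\cF$ and $\cG$ be the structure sheaves of these gerbes. Then $\cF\ostar\cG\simeq q_\ast\cO_W$, where $W$ is the base change of $\bM^\ext$ to $\B\G_m^2$. We keep the letter $q$ for the proper map $W\to\bM$.

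	Let $L$ be the character $(-1,1)$ of $\G_m^2$. The restriction of $\cE$ to $\B\G_m^2$ splits, so $W$ is the product over $\B\G_m^2$ of the smooth stack ${}^{\mathsf{cl}}W$ and the relative spectrum of
	\[
		\Sym\Big(\bigoplus_{i\geq1}\Ext^{i+1}(E'',E')^\vee\otimes L\,[i]\Big)\ .
	\]
	This algebra has a generator of positive even degree. Hence, for infinitely many $j$, the sheaf $\pi_j\cO_W$ is a nonzero direct sum of powers of $L$. We distinguish two cases.

	Suppose that $E'\not\simeq E''$ or that $\Ext^1(E'',E')\neq0$. Choose an extension $E$ of $E''$ by $E'$, non-split if $E'\simeq E''$. Then $\Hom(E',E)=\C$, so $q^{-1}(E)$ is a single point. Thus $q$ is finite over an open neighborhood of $E$. There $q_\ast$ is $t$-exact and conservative, and so $q_\ast\cO_W$ is unbounded.

	Otherwise $E'\simeq E''$ and $\Ext^1(E',E')=0$. Then ${}^{\mathsf{cl}}W$ is the classifying stack of a Borel subgroup of $\Aut(E'\oplus E')=\GL_2$. It is a $\mathbb P^1$-bundle over the closed substack $\B\GL_2\subset\bM$. Powers of $L$ have even degree on $\mathbb P^1$, so they are never acyclic. The spectral sequence $R^aq_\ast\pi_j\cO_W\Rightarrow\pi_{j-a}q_\ast\cO_W$ degenerates, because $a\in\{0,1\}$. Again $q_\ast\cO_W$ is unbounded.

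	It remains to treat $\bM=\bfCoh(X)$ and $\bM=\bfCoh(X_\Dol)$. Higgs sheaves are coherent sheaves on $T^\ast X$ that are finite over $X$, with the same $\Ext$ groups. Put $X'\coloneqq X$ in the first case and $X'\coloneqq T^\ast X$ in the second. If (2) fails, then $\dim X'\geq3$. For a point $x\in X'$ we get $\Ext^3(\cO_x,\cO_x)\simeq\Lambda^3T_xX'\neq0$. So (2) fails on the stack of zero-dimensional (Higgs) sheaves. That stack is of finite length and is open and closed in $\bM$, so the previous case applies.
\end{proof}

\begin{corollary}\label{cor:range}
	The Hall product on $\bfCoh(Y)$ preserves bounded coherent complexes exactly in the three cases listed in Theorem~\ref{thm:C}.
\end{corollary}

\begin{proof}
	For $X$ and $X_\Dol$, the last paragraph of the proof shows that (2) is equivalent to $\dim X'\leq2$. For $X_\B$ and $X_\dR$ we have $\Ext^i(E'',E')\simeq H^i(X,L)$, where $L$ is the local system attached to $E''^\vee\otimes E'$. If $n\leq1$, condition (2) holds. If $n\geq2$, it includes the vanishing of $H^{2n-1}$ for all local systems. By Poincar\'e duality, this is equivalent to the vanishing of $H^1$ for all local systems.
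\end{proof}

\begin{remark}
	Theorems~\ref{thm:wb} and~\ref{thm:range} can be combined. Let $\bM$ be of finite length. Let $\bM^\circ$ be the saturated open substack of objects whose semisimplification has no self-extensions of odd degree $\geq3$. Then $\Sigma^{-1}\bM^\circ\subset\bM^\circ\times\bM^\circ$, and the first part of the proof applies over $\Sigma^{-1}\bM^\circ$. So the weakly bounded complexes that are bounded on $\bM^\circ$ form a monoidal subcategory of $\Cohwb(\bM)$. In homological dimension at most two, this subcategory is exactly the categorified Hall algebra of \cite{PS}.
\end{remark}

\subsection{The Zariski-local obstruction}

On a stack that is not quasi-compact, Porta and Sala work with the system of categories $\Cohb(U)$, for $U$ quasi-compact and open. In dimension at least three this system cannot in general be enlarged without damaging its K-theory.

\begin{proposition}\label{prop:local}
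	Suppose that $n\geq3$ and that $H^i(X,\cO_X)=0$ for $i>0$. Let $U\simeq\B\G_m$ be the open substack of $\bfCoh(X)$ whose only point is $\cO_X$. There are coherent sheaves $\cF$ and $\cG$ on $\bfCoh(X)$ such that $[\cO_U]=0$ in $K_0(\cD)$ for every thick subcategory $\cD\subset\QCoh(U)$ containing $(\cF\ostar\cG)|_U$.
\end{proposition}

\begin{proof}
	Fix $x\in X$, with ideal sheaf $I_x$. Let $\cF$ and $\cG$ be the structure sheaves of the reduced closures of the points $I_x$ and $\cO_x$. The restriction of the product to $U$ only involves $\cF$ on the open substack of torsion-free sheaves of rank one. In that substack $I_x$ is a closed point.

	We have $\Hom(\cO_x,I_x)=0$ and $\Ext^1(\cO_x,I_x)=\C$, and the non-split extension is $\cO_X$. Computing as in the proof of Theorem~\ref{thm:range}, we find
	\[
		(\cF\ostar\cG)|_U\simeq\cO_U\otimes\Sym\Big(\bigoplus_{i\geq1}\Ext^{i+1}(\cO_x,I_x)^\vee[i]\Big)\ .
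	\]
	Since $\Ext^2(\cO_x,\cO_X)=0$, the group $\Ext^3(\cO_x,I_x)$ contains $\Ext^2(\cO_x,\cO_x)\neq0$. So $\cH\coloneqq\bigoplus_{k\geq0}\cO_U[2k]$ is a direct summand of the product, and it belongs to $\cD$. The equivalence $\cH\simeq\cO_U\oplus\cH[2]$ gives the claim.
\end{proof}

\section{Decategorification}\label{s:decat}

Throughout this section $\bM$ is of finite length.

\subsection{Completed G-theory}\label{ss:K}

Fix $r$ and $w$. Choose representations $V_1\subset V_2\subset\cdots$ of $\GL_N$ of central weight $w$, such that every irreducible representation of that weight occurs in some $V_\ell$. Put $\cC\coloneqq\Coh^\heartsuit(\bM_r)_w$, and let $\cC_\ell\subset\cC$ be the kernel of $\Phi_{V_\ell}$. We define
\[
	\widehat G(\bM_r)_w\coloneqq\lim_\ell K(\cC/\cC_\ell)\ ,\qquad
	\overline G_0(\bM_r)_w\coloneqq\lim_\ell K_0(\cC/\cC_\ell)\ .
\]
The second group is a completion of $G_0(\bM_r)_w$. By the Milnor sequence it is a quotient of $\pi_0\widehat G(\bM_r)_w$.

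\begin{theorem}\label{thm:K}
	There is an equivalence $K(\Cohwb(\bM_r)_w)\simeq\widehat G(\bM_r)_w$. The image of $[\cF]$ in $K_0(\cC/\cC_\ell)$ is the finite sum $\sum_i(-1)^i[\pi_i\cF]$.
\end{theorem}

\begin{proof}
	Write $\cW\coloneqq\Cohwb(\bM_r)_w$ and $\cD\coloneqq\Cohb(\bM_r)_w$. Let $\cI_\ell\subset\cW$ be the subcategory of $V_\ell$-negligible objects, and put $\cD_\ell\coloneqq\cD\cap\cI_\ell$.

	\textit{Step 1: the quotients.} For $\cF\in\cW$ and $m\gg0$, the fiber of $\cF\to\tau_{\leq m}\cF$ lies in $\cI_\ell$. So the functor $\cD/\cD_\ell\to\cW/\cI_\ell$ between Verdier quotients is essentially surjective. Morphisms to $\cG$ in $\cW/\cI_\ell$ are computed by a filtered colimit over the maps $\cG\to\cG'$ with fiber in $\cI_\ell$. If $\cG$ is bounded, truncation shows that the maps with $\cG'$ bounded are cofinal. Hence the functor is an equivalence.

	The categories $\cD$ and $\cD_\ell$ have bounded $t$-structures with hearts $\cC$ and $\cC_\ell$. By the theorem of the heart \cite{Bar}, they have the same K-theory as their hearts. The localization theorems for Verdier and Serre quotients then give $K(\cW/\cI_\ell)\simeq K(\cC/\cC_\ell)$, together with the stated formula for $[\cF]$. We obtain a tower of fiber sequences
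	\[
		K(\cI_\ell)\longrightarrow K(\cW)\longrightarrow K(\cC/\cC_\ell)\ .
	\]
	It remains to prove that $\lim_\ell K(\cI_\ell)\simeq0$.

	\textit{Step 2: products.} Let $\cU\subset\prod_\ell\cI_\ell$ be the stable subcategory of sequences that are uniformly bounded below. We claim that $K(\cU)\simeq\prod_\ell K(\cI_\ell)$; a similar reduction is made in \cite{BKW}. By \cite[Theorem~1.3]{KW}, K-theory commutes with arbitrary products of stable $\infty$-categories. So we only have to compare $\cU$ with $\prod_\ell\cI_\ell$.

	For $\gamma\colon\mathbb N\to\mathbb N$, let $[2\gamma]$ be the functor that shifts the $\ell$-th entry by $2\gamma(\ell)$. Then $\prod_\ell\cI_\ell$ is the filtered union of the subcategories $\cU[-2\gamma]$. Each of them is equivalent to $\cU$, and the inclusions correspond to functors $[2\delta]\colon\cU\to\cU$ with $\delta\geq0$. Define an endofunctor of $\cU$ by $D(\cF)_\ell\coloneqq\bigoplus_{0\leq k<\delta(\ell)}\cF_\ell[2k]$. Then
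	\[
		\id\oplus D[2]\simeq D\oplus[2\delta]\ .
	\]
	By additivity, $[2\delta]$ acts as the identity on $K_\ast(\cU)$. Since K-theory commutes with filtered colimits, the claim follows.

	\textit{Step 3: a swindle.} Define two endofunctors of $\cU$ by
	\[
		\mathsf{sh}(\cF)_\ell\coloneqq\cF_{\ell+1}\ ,\qquad\mathsf{sum}(\cF)_\ell\coloneqq\bigoplus_{k\geq0}\cF_{\ell+k}[2k]\ .
	\]
	We check that the second is well defined. The sum is almost perfect because the $\cF_\ell$ are uniformly bounded below. It is weakly bounded because, for each $m$, all but finitely many summands are $V_m$-negligible. It is also $V_\ell$-negligible, and it is bounded below uniformly in $\ell$.

	The two functors commute, and $\mathsf{sum}\simeq\id\oplus(\mathsf{sh}\circ\mathsf{sum})[2]$. Thus $1-\mathsf{sh}$ is invertible on $K_\ast(\cU)$, with inverse $\mathsf{sum}$. By Step~2, $\lim_\ell K(\cI_\ell)$ is the fiber of $1-\mathsf{sh}$ on $K(\cU)$. It therefore vanishes.
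\end{proof}

\begin{corollary}\label{cor:ring}
	\hfill
	\begin{enumerate}
		\item The spectrum $\bigoplus_{r,w}\widehat G(\bM_r)_w$ is an $\mathbb E_1$-ring.
		\item The group $\overline G_0(\bM)\coloneqq\bigoplus_{r,w}\overline G_0(\bM_r)_w$ is an associative ring. Its product is continuous in each degree and is given on coherent sheaves by \eqref{eq:sum}.
		\item The group $\overline G_0(\bM_r)_w$ surjects onto the weight $w$ part of $G_0$ of the stable locus. The group $\overline G_0(\bM_r)_0$ surjects onto $G_0(M_r)$.
	\end{enumerate}
\end{corollary}

\begin{proof}
	K-theory is lax monoidal, so (1) follows from Theorems~\ref{thm:wb} and~\ref{thm:K}. By Lemma~\ref{lem:continuity}, the class of $\cF\ostar\cG$ at a given level $\ell$ depends only on the classes of $\cF$ and $\cG$ at some level $\ell'$. This gives (2).

	The truncation of the stable locus is saturated, and it is a $\G_m$-gerbe over its image in $M_r$. On it, $\Phi_{V_\ell}$ detects every nonzero sheaf of weight $w$ as soon as $V_\ell\neq0$. So restriction factors through $\cC/\cC_\ell$, and it is surjective on $G_0$. For $w=0$, the functor $h_\ast$ factors through $\cC/\cC_\ell$ for large $\ell$. It is surjective on $G_0$ because $h_\ast h^\ast\simeq\id$ on coherent sheaves, $h^\ast$ being the underived pullback.
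\end{proof}

The quotients $\cC/\cC_\ell$ have a concrete description. Let $\cA_\ell\coloneqq h_\ast\mathcal E\mathit{nd}(V_\ell)$, a coherent sheaf of algebras on $M_r$. The exact functor $\Phi_{V_\ell}\colon\cC\to\Coh^\heartsuit(\cA_\ell)$ has the left adjoint $-\otimes_{\cA_\ell}V_\ell$. The unit is an isomorphism on free modules, hence on all modules by right exactness. Therefore
\begin{equation}\label{eq:Morita}
	\cC/\cC_\ell\simeq\Coh^\heartsuit(\cA_\ell)\ .
\end{equation}

Call $\cF\in\QCoh(\bM_r)_w$ \textit{admissible} if $\bigoplus_i\Phi_V(\pi_i\cF)$ is coherent for every $V$. The elements $\sum_i(-1)^i[\Phi_{V_\ell}(\pi_i\cF)]\in G_0(\cA_\ell)$ then define a class $[\cF]\in\overline G_0(\bM_r)_w$.

\begin{lemma}\label{lem:admissible}
	If $\cF$ and $\cG$ are admissible, then so is $\cF\ostar\cG$, and $[\cF\ostar\cG]=[\cF]\cdot[\cG]$.
\end{lemma}

\begin{proof}
	Fix a representation $V'$. Only finitely many $\pi_i\cF$ fail to be $V'$-negligible. Each of these is the union of its coherent subsheaves, so it has a coherent subsheaf with $V'$-negligible quotient. Thus $\cF$ is a finite extension of $V'$-negligible complexes and shifts of coherent sheaves. The same holds for $\cG$. At any given level, Lemma~\ref{lem:continuity} now reduces both claims to the case of coherent sheaves.
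\end{proof}

\subsection{Zero-dimensional sheaves}

Let $X$ be smooth and quasi-projective, and let $\bM_d$ be the derived stack of sheaves of length $d$ on $X$. Here $N=d$. For $\lambda\in\Z^d$ put $|\lambda|\coloneqq\sum_i\lambda_i$. We define
\[
	\Sh_{d,w}(X)\coloneqq\Big(\prod_{|\lambda|=w}K_0(X^d)_\Q\,z^\lambda\Big)_{\mathfrak S_d}\ ,\qquad\Sh(X)\coloneqq\bigoplus_{d,w}\Sh_{d,w}(X)\ ,
\]
where the coinvariants are taken for the simultaneous permutation of factors and variables. For $f\in\Sh_{r,a}(X)$ and $g\in\Sh_{d-r,b}(X)$, the shuffle product is
\begin{equation}\label{eq:shuffle}
	f\ast g\coloneqq\big(f(z_1,\ldots,z_r)\boxtimes g(z_{r+1},\ldots,z_d)\big)\prod_{i\leq r<j}\zeta_{ij}(z_j/z_i)\ .
\end{equation}
Here $\zeta_{ij}$ is the pullback of the series $\zeta$ of Theorem~\ref{thm:E} from the $i$-th and $j$-th factors.

Only the terms of the last product that have degree $\lambda_{r+1}+\cdots+\lambda_d-b$ in $z_{r+1},\ldots,z_d$ contribute to the coefficient of $z^\lambda$. There are finitely many of them. So \eqref{eq:shuffle} is well defined, and it is continuous for the product topology.

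\begin{theorem}\label{thm:shuffle}
	There is an isomorphism of algebras
	\[
		\Sh(X)\simeq\bigoplus_{d,w}\ \lim_\ell\big(K_0(\Coh^\heartsuit(\bM_d)_w/\cC_\ell)\otimes\Q\big)\ .
	\]
\end{theorem}

\begin{proof}
	Let $\Lambda_\ell$ be the finite set of $\lambda\in\Z^d$ with $|\lambda|=w$ and $\sum_i\lambda_i^2\leq\ell$. We take for $V_\ell$ the sum of the irreducible representations of $\GL_d$ with highest weight in $\Lambda_\ell$. Its set of weights is exactly $\Lambda_\ell$, and each of them is an extremal weight of a summand.

	\textit{Step 1: the map.} Let $\sigma\colon X^d\times\B\G_m^d\to\bM_d$ classify the direct sum of $d$ skyscraper sheaves. It lies over a finite map $\nu\colon X^d\to M_d$, whose geometric fibers are the $\mathfrak S_d$-orbits. The frame bundle of $\sigma^\ast\cV$ is $X^d\times(\GL_d/\G_m^d)$, which is affine over $M_d$. So $\sigma$ is affine. For a coherent sheaf $f$ on $X^d$ we have
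	\[
		\Phi_V(\sigma_\ast(f\boxtimes z^\lambda))\simeq\nu_\ast f\otimes(V_\lambda)^\vee\ ,
	\]
	where $V_\lambda$ is the weight space. Hence $\sigma_\ast(f\boxtimes z^\lambda)$ is admissible, and it is $V_\ell$-negligible for $\lambda\notin\Lambda_\ell$. We obtain exact $\mathfrak S_d$-invariant functors
	\[
		\Psi_\ell\colon\bigoplus_{\lambda\in\Lambda_\ell}\Coh^\heartsuit(X^d)\longrightarrow\Coh^\heartsuit(\cA_\ell)\ .
	\]
	By \eqref{eq:Morita}, they induce in the limit a continuous map from $\Sh(X)$ to the algebra in the statement.

	\textit{Step 2: multiplicativity.} By continuity we may assume that $f$ and $g$ are coherent sheaves twisted by characters. Put $\cH\coloneqq\sigma_\ast f\boxtimes\sigma_\ast g$, and consider the tower $q_\ast(p^\ast\cH\otimes\cJ_k)$. Its term for $k=0$ is $\sigma_\ast f\ostar\sigma_\ast g$. Its terms for $k\gg0$ are $V_\ell$-negligible, by Corollary~\ref{cor:filtration}(1), \eqref{eq:saturated} and \eqref{eq:exact}. Its successive cofibers are
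	\[
		\Sigma_\ast(\cH\otimes\Sym^k\cE)\simeq\sigma_\ast\big((f\boxtimes g)\otimes\Sym^k((\sigma\times\sigma)^\ast\cE)\big)\ .
	\]
	The family of complexes $\mathsf R\Hom(\cO_y,\cO_x)$ on $X\times X$ is the derived dual of $\cO_\Delta$. Therefore
	\[
		(\sigma\times\sigma)^\ast\cE\simeq\bigoplus_{i\leq r<j}\cO_{\Delta_{ij}}[-1]\otimes z_j/z_i\ .
	\]
	Summing the classes of the cofibers gives the image of \eqref{eq:shuffle}. By Lemma~\ref{lem:admissible}, the map is multiplicative.

	\textit{Step 3: reduction to a point of $M_d$.} It suffices to show that each $\Psi_\ell$ induces an isomorphism from the $\mathfrak S_d$-coinvariants of the rational K-groups of its source to $G_\ast(\cA_\ell)_\Q$. We prove this in all degrees at once.

	On each summand, $\Psi_\ell$ is the tensor product with a $(\nu_\ast\cO,\cA_\ell)$-bimodule that is free over $\nu_\ast\cO$. It can therefore be base changed to any noetherian scheme over $M_d$, compatibly with flat pullback and with pushforward along closed immersions. Taking rational coinvariants is exact. By localization, d\'evissage \cite{Qui} and noetherian induction, we may replace $M_d$ by the spectrum of the residue field $\kappa$ of one of its points.

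	We then have finite-dimensional algebras over $\kappa$. Choose a finite Galois extension $\kappa'$ that splits their semisimple quotients. By the transfer argument, their rational G-theory is the Galois invariant part of their rational G-theory over $\kappa'$. Over $\kappa'$, d\'evissage gives $G_\ast\simeq K_\ast(\kappa')\otimes G_0$, and our map is $K_\ast(\kappa')$-linear. So it is enough to prove bijectivity on $G_0$ over a geometric point $y$ of $M_d$.

	\textit{Step 4: triangularity.} The fiber of $h$ over $y$ has a unique closed point $E=\bigoplus_j\cO_{x_j}^{\oplus m_j}$, where the $x_j$ are distinct. Its automorphism group $L=\prod_j\GL_{m_j}$ is a Levi subgroup of $\GL_d$. The simple coherent sheaves on this fiber are the irreducible representations $\rho_\mu$ of $L$, placed at $E$.

	Taking invariants commutes with base change, so \eqref{eq:Morita} also holds on the fiber. Any simple module $Q$ is the image under $\Phi_{V_\ell}$ of a simple quotient of $Q\otimes_{\cA_\ell}V_\ell$. Hence the target has a basis indexed by the $\rho_\mu$ that occur in $V_\ell$. These are exactly the $\rho_\mu$ with $\mu\in\Lambda_\ell$. Indeed, all weights of $V_\ell$ lie in $\Lambda_\ell$, and an extremal vector whose weight is $L$-dominant is a highest weight vector for $L$.

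	The coinvariants of the source have a basis indexed by the $\mathfrak S_d$-orbits of pairs $(t,\lambda)\in\nu^{-1}(y)\times\Lambda_\ell$. Fix $t$. Its stabilizer is the Weyl group of $L$, so these orbits also correspond to the $L$-dominant elements $\lambda\in\Lambda_\ell$. The functor $\sigma_\ast$ sends $(t,\lambda)$ to the induced representation
	\[
		\mathsf{Ind}_{\G_m^d}^L(z^\lambda)\simeq\bigoplus_\mu\rho_\mu^{\oplus\dim(\rho_\mu)_\lambda}\ .
	\]
	The matrix $(\dim(\rho_\mu)_\lambda)$ is unitriangular for the dominance order of $L$. It is therefore invertible.
\end{proof}

\end{document}
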